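\documentclass[journal]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Quantum Capacity of a Channel That Violates the CHSH Inequality is Always Positive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when a finite-dimensional quantum channel has positive quantum capacity. We prove that any violation of the Clauser--Horne--Shimony--Holt (CHSH) inequality across the channel is sufficient, however small the violation is. Consequently, the capacity is positive if and only if some tensor power of the channel violates CHSH, and every bipartite state that violates CHSH can be distilled with one-way communication. The achievability proof uses two pure input states whose weight lies mostly on far-away signals. They give the receiver an approximate Z-channel, while an analytic continuation keeps the leakage to the environment small. For the qubit depolarizing channel, we deduce that the quantum capacity is positive up to error probability $0.2212$. The best certified value we know of is below $0.195$, and the no-cloning bound is $1/4$.
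\end{abstract}

\section{Introduction}

The quantum capacity $Q(\N)$ is the largest rate at which qubits can be sent reliably through a channel $\N$. It equals the regularized coherent information \cite{lloyd,devetak}, but this formula is of little help in deciding whether $Q(\N)$ is zero. For every $n$, there is a channel of positive capacity whose coherent information vanishes on $n$ uses \cite{cubitt}. Even for the qubit depolarizing channel, the noise level at which the capacity vanishes is unknown. Three decades of code design have moved the certified lower bound from $0.189$ \cite{bdsw} to about $0.195$ \cite{certified}, against an upper bound of $1/4$ \cite{bruss}.

A simpler test of a channel is to send half of an entangled state through it and check the CHSH inequality \cite{chsh}. A channel of positive capacity passes this test after enough uses. The converse is far from evident, because a violation can be arbitrarily weak, whereas a quantum code must be nearly perfect. A violation is known to imply that entanglement can be distilled with \emph{two-way} classical communication \cite{masanes}. Quantum capacity allows no feedback, and for it the known bounds require a substantial violation \cite{afb}.

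In this paper, we show that every violation is enough. We prove the same for a weaker condition, the failure of a symmetrized Schwarz inequality, which can be checked by hand on small blocks. A block of three qubits then yields the new bound for the depolarizing channel.

Our starting point is an idea of Nam and Lee \cite{namlee} for the classical Gaussian wiretap channel with quantized outputs. They move one point of a binary input far away, so that each receiver sees a Z-channel, and the sign of the secrecy rate is then decided by which of two Gaussian tails is steeper. We adapt this idea in two ways. Our eavesdropper is the environment, which may perform any measurement, so its tail has to be controlled through analyticity. Moreover, quantum communication forbids private randomness at the encoder, so both input symbols have to be pure states.

Section~\ref{sec:problem} describes the model and earlier work. Section~\ref{sec:ach} proves that a positive rate is achievable, and Section~\ref{sec:dep} treats the depolarizing channel. Section~\ref{sec:conc} lists what remains open.

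\subsection{Notations}
All quantum systems are finite-dimensional. Entropies are in bits, $S(\cdot)$ is the von Neumann entropy, and $h(\cdot)$ is the binary entropy. The operator norm is $\|\cdot\|$ and the trace norm is $\|\cdot\|_1$. Inner products are linear in the second argument, and identity factors in tensor products are omitted. A bar denotes complex conjugation, and $\sigma_x,\sigma_y,\sigma_z$ are the Pauli matrices.

\section{Problem Formulation}\label{sec:problem}

\subsection{Model}
A channel $\N$ from $A$ to $B$ is described by an isometry $V:A\to B\otimes E$. The receiver obtains $\N(\rho)=\tr_E V\rho V^\dagger$, and the environment obtains $\N^c(\rho)=\tr_B V\rho V^\dagger$. We write $T(K)=V^\dagger KV$ for the adjoint of $\N$. The coherent information is
\begin{equation}
I_c(\rho,\N)=S(\N(\rho))-S(\N^c(\rho)),
\end{equation}
and the coding theorem \cite{lloyd,devetak} states that
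\begin{equation}\label{eq:lsd}
Q(\N)=\sup_{n,\rho}\frac1n I_c(\rho,\N^{\otimes n}).
\end{equation}

A state $\rho_{RB}$ \emph{violates CHSH} if there are Hermitian contractions $F_0,F_1$ on $R$ and $G_0,G_1$ on $B$ with
\begin{equation}\label{eq:chsh}
\tr\rho_{RB}\big[(F_0+F_1)\otimes G_0+(F_0-F_1)\otimes G_1\big]>2.
\end{equation}
The channel $\N$ violates CHSH if $(\mathrm{id}\otimes\N)(\rho_{RA})$ does so for some input $\rho_{RA}$. By \cite{wpf}, this means that $T$ maps some two binary measurements to a pair that is not jointly measurable.

Every channel obeys the Schwarz inequality $T(K)^\dagger T(K)\le T(K^\dagger K)$ \cite{choi}. We say that $\N$ obeys the \emph{symmetrized Schwarz inequality} if
\begin{equation}\label{eq:S}
2\,T(K)^\dagger T(K)\le T(K^\dagger K+KK^\dagger)
\end{equation}
for every operator $K$ on $B$. Adding a multiple of the identity to $K$ changes both sides by the same operator.

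\subsection{Previous Work and Our Contribution}

\subsubsection{Positivity of the Quantum Capacity}
The capacity vanishes for antidegradable channels and for channels whose Choi state has a positive partial transpose (PPT). Further mechanisms have been found recently; see \cite{zhuwang} and \cite{hirche}. The latter uses comparisons of Fisher information to prove that a capacity is \emph{zero}. In the other direction, rare perturbations of a pure input can certify a positive capacity through a logarithmic singularity of the entropy \cite{siddhu,singhdatta}. That test needs an output that is not of full rank, so it does not apply to depolarizing noise.

For the depolarizing channel with total error probability $p$, hashing works up to $p\approx0.1893$ \cite{bdsw}, and degenerate stabilizer codes work up to $p\approx0.1913$ \cite{dss,fw}. Permutation-invariant codes do better \cite{agarwal}, and an exact certificate is available at $p=0.194868$ \cite{certified}. Ahmed \emph{et al.} \cite{choir} continue this line through a connection with bosonic Gaussian channels. For those channels, non-Gaussian inputs are known to improve the threshold \cite{mele}.

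\subsubsection{Bell Violation and Distillation}
PPT states \cite{wernerwolf} and states with a symmetric extension \cite{tds} satisfy CHSH, and both classes are closed under tensor powers. Thus the two classical reasons for zero capacity also rule out a violation. Masanes \cite{masanes} proved that a state is two-way distillable exactly when some tensor power violates CHSH after filtering on both sides. For one-way distillation, Arnon-Friedman and Bancal \cite{afb} bound the coherent information in terms of the CHSH value. Their bound is positive only when the left side of \eqref{eq:chsh} exceeds about $2.2$.

\subsubsection{Our Contribution}
First, we lower this value to $2$, which is optimal. This gives an exact characterization of the channels with positive quantum capacity. Second, we show that the depolarizing channel has positive capacity for $p\le0.2212$. This goes past $p\approx0.2197$, where a single use stops violating CHSH. We know of no earlier bound that reaches either value.

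Besides the idea from \cite{namlee}, we borrow three standard tools. They are the local Gaussian approximation of many copies of a state \cite{gutakahn}, the rotation of contours that underlies Hardy's uncertainty principle \cite{hardy}, and the pole-pushing argument from Runge's theorem. The last is applied alternately to the ket and to the bra, which is what keeps our inputs pure.

\section{Achievability of a Positive Quantum Rate}\label{sec:ach}

\begin{theorem}\label{thm:main}
If $\N$ violates CHSH, or more generally if it fails the symmetrized Schwarz inequality \eqref{eq:S}, then $Q(\N)>0$.
\end{theorem}

We first explain the construction informally. A violation yields orthonormal inputs $\psi$ and $\varphi$. From them we form the product signals
\begin{equation}\label{eq:signal}
\psi_s^n=e^{-s^2/2}\big(\psi+s\varphi/\sqrt n\big)^{\otimes n},\qquad s\in\mathbb C.
\end{equation}
For large $n$ and real $s$, the receiver can measure $s$ with Gaussian noise whose tail is $e^{-as^2}$. The response of any measurement of the environment extends to an entire function of $s$ that grows at most like $e^{b(\Im s)^2}$. The violation guarantees that $a>b$.

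Now choose $z\in(b,a)$ and consider the formal vector
\begin{equation}
\Phi=\int_{\mathbb R} e^{zs^2/2}\,\psi^n_s\,ds ,
\end{equation}
whose weight escapes to infinity. Since $z<a$, it produces finite mass in every bounded window of the receiver, and this mass grows without bound as the window widens. Since $z>b$, the integral that defines $\N^c(\ket\Phi\bra\Phi)$ acquires a finite value after its contour is rotated. We construct two genuine vectors $\Phi_0,\Phi_1$ that both look like $\Phi$ in the window, and for which $\N^c(\ket{\Phi_0}\bra{\Phi_1})$ has a trace norm bounded independently of the window. The input symbols are $\Phi_0\pm\Phi_1$. The minus symbol almost never falls in the window, so the receiver has a Z-channel. The environment distinguishes the two symbols much less well.

The proof consists of four lemmas. The first extracts $\psi$ and $\varphi$. For a unit vector $\psi$, consider the real subspace $\{LV\psi: L=L^\dagger\text{ on }B\}$ of $B\otimes E$. Let $P$ be the orthogonal projection onto it for the real inner product $\Re\langle\cdot,\cdot\rangle$. For $\varphi\perp\psi$, define
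\begin{align}
\eta(\varphi)&=\|PV\varphi\|^2 \nonumber\\
&=\max_{L=L^\dagger}\big\{2\Re\langle V\varphi,LV\psi\rangle-\|LV\psi\|^2\big\}.\label{eq:eta}
\end{align}
This is one quarter of the receiver's quantum Fisher information \cite{bc} in the direction $\varphi$.

\begin{lemma}\label{lem:red}
A channel that violates CHSH fails \eqref{eq:S}. A channel that fails \eqref{eq:S} has orthonormal inputs $\psi,\varphi$ with
\begin{equation}\label{eq:adv}
\eta(\varphi)+\eta(i\varphi)>1.
\end{equation}
\end{lemma}

\begin{IEEEproof}
The expression in \eqref{eq:chsh} is affine in each $F_j$, so we may assume $F_j^2=1$. By Jordan's lemma, $F_0$ and $F_1$ split into common blocks of size at most two. The operator
\[
(F_0+F_1)\otimes T(G_0)+(F_0-F_1)\otimes T(G_1)
\]
has norm greater than $2$ on some block. This is impossible on a block where $F_0$ and $F_1$ commute. On any other block, we may write $F_0+F_1=2\cos\theta\,\sigma_x$ and $F_0-F_1=2\sin\theta\,\sigma_y$. The operator is then off-diagonal, with entries $2T(K)$ and $2T(K)^\dagger$, where $K=\cos\theta\,G_0+i\sin\theta\,G_1$. Hence $\|T(K)\|>1$, while
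\[
K^\dagger K+KK^\dagger=2(\cos^2\theta\,G_0^2+\sin^2\theta\,G_1^2)\le2.
\]
So \eqref{eq:S} fails.

Next, suppose that \eqref{eq:S} fails for some $K$ in the expectation of a unit vector $\psi$. After subtracting a constant from $K$, we have $\langle\psi,T(K)\psi\rangle=0$. Write $K=K_1+iK_2$ with $K_j$ Hermitian, and put $c=\|T(K)\psi\|$. The failure reads
\begin{equation}\label{eq:fail}
c^2>\|K_1V\psi\|^2+\|K_2V\psi\|^2.
\end{equation}
The unit vector $\varphi=T(K)\psi/c$ is orthogonal to $\psi$, and
\begin{align*}
c&=\Re\langle V\varphi,K_1V\psi\rangle-\Re\langle iV\varphi,K_2V\psi\rangle\\
&\le\sqrt{\eta(\varphi)}\,\|K_1V\psi\|+\sqrt{\eta(i\varphi)}\,\|K_2V\psi\|.
\end{align*}
The Cauchy--Schwarz inequality and \eqref{eq:fail} give \eqref{eq:adv}.
\end{IEEEproof}

The second lemma is the Z-channel comparison.

\begin{lemma}\label{lem:Z}
Let $\Phi_0,\Phi_1$ be input vectors of a channel $\N$, not necessarily normalized, and let $0\le\Lambda\le1$ act on $B$. Put $\Phi_\pm=\Phi_0\pm\Phi_1$ and $t_\pm=\langle\Phi_\pm,T(\Lambda)\Phi_\pm\rangle$. If
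\begin{equation}\label{eq:Zcond}
(t_++t_-)\Big[1-h\Big(\frac{t_-}{t_++t_-}\Big)\Big]>4\big\|\N^c(\ket{\Phi_0}\bra{\Phi_1})\big\|_1,
\end{equation}
then $I_c(\rho,\N)>0$ for some $\rho$.
\end{lemma}

\begin{IEEEproof}
Let $Z=\|\Phi_+\|^2+\|\Phi_-\|^2$. Draw $U=\pm$ with probability $\|\Phi_\pm\|^2/Z$ and send the normalized vector $\Phi_U$. Call the average input $\rho$. A pure input gives equal entropies on $B$ and $E$, so, as in \cite{sw},
\[
I_c(\rho,\N)=H(U|E)-H(U|B).
\]
The receiver can measure $\{\Lambda,1-\Lambda\}$. Bounding the entropy of $U$ by one bit on the second outcome gives
\[
H(U|B)\le1-\frac{t_++t_-}{Z}\Big[1-h\Big(\frac{t_-}{t_++t_-}\Big)\Big].
\]
Since $\ket{\Phi_+}\bra{\Phi_+}-\ket{\Phi_-}\bra{\Phi_-}=2\ket{\Phi_0}\bra{\Phi_1}+2\ket{\Phi_1}\bra{\Phi_0}$, the entropy bound in Appendix~A gives
\[
H(U|E)\ge1-\frac4Z\big\|\N^c(\ket{\Phi_0}\bra{\Phi_1})\big\|_1 .
\]
Subtracting the two bounds proves the claim.
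\end{IEEEproof}

From now on, fix $\psi,\varphi$ satisfying \eqref{eq:adv}. The sum in \eqref{eq:adv} is the trace of the real quadratic form $\eta$ on the plane $\mathbb C\varphi$. We change the phase of $\varphi$ so that this form is diagonal, which leaves the sum unchanged. Put $\eta_1=\eta(\varphi)$ and $\eta_2=\eta(i\varphi)$. Choose Hermitian $L_1,L_2$ with
\[
L_1V\psi=PV\varphi,\qquad L_2V\psi=P(iV\varphi).
\]
For $L=\alpha L_1+\beta L_2$ with real $\alpha,\beta$, and for $s\in\mathbb C$, we then have
\begin{align}
\langle V\psi,LV\psi\rangle&=0,\qquad
\|LV\psi\|^2=\alpha^2\eta_1+\beta^2\eta_2,\label{eq:mom1}\\
\Re\langle sV\varphi,LV\psi\rangle&=\alpha\eta_1\Re s+\beta\eta_2\Im s.\label{eq:mom2}
\end{align}
The first identity holds because $V\psi$ lies in the range of $P$ and is orthogonal to $V\varphi$. Identity \eqref{eq:mom2} implies $\langle V\varphi,L_1V\psi\rangle=\eta_1$. The two tail exponents are
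\begin{equation}
a=2\eta_1,\qquad b=2(1-\eta_2),\qquad\text{so that }0\le b<a.
\end{equation}

For $s,t\in\mathbb C$, we always write $u=(s+t)/2$ and $v=(s-t)/2$. Let $\mathcal B$ be the Banach space of entire functions $M$ on $\mathbb C^2$ for which the norm $\sup|M|e^{-q}$ is finite, where
\begin{equation}\label{eq:q}
q(s,t)=b(\Im u)^2+2(\Im v)^2-a(\Re v)^2 .
\end{equation}
Since $q\le0$ on $\mathbb R^2$, every finite complex measure on $\mathbb R^2$ defines an element of the dual space $\mathcal B^*$. For $R>0$, let $f_R(y)=\max\{1-|y|/R,0\}$. For real $s,t$, define
\begin{equation}\label{eq:k}
k_R(s,t)=e^{-2v^2}\sqrt{\frac a\pi}\int_{\mathbb R}f_R(y)\,e^{-a(y-u)^2}dy .
\end{equation}

The third lemma describes the two outputs for large $n$.

\begin{lemma}\label{lem:lim}
(i) There are operators $0\le\Lambda_n\le1$ on $B^{\otimes n}$ such that, for all real $s,t$,
\[
\langle\psi^n_t,T^{\otimes n}(\Lambda_n)\psi^n_s\rangle\to k_R(s,t).
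\]
(ii) Let $\mu_0,\mu_1$ be finitely supported complex measures on $\mathbb R$, and let $\Phi_j^n=\int\psi^n_s\,d\mu_j(s)$. Then
\[
\limsup_{n\to\infty}\big\|(\N^c)^{\otimes n}(\ket{\Phi^n_0}\bra{\Phi^n_1})\big\|_1\le\|\mu_0\otimes\bar\mu_1\|_{\mathcal B^*}.
\]
\end{lemma}

\begin{IEEEproof}
Write $V_n=V^{\otimes n}$. For an operator $L$ on $B$, let $\hat L=n^{-1/2}\sum_{j}L^{(j)}$ be its normalized sum over the $n$ outputs. Note that $\|\psi^n_s\|\le e^{(\Im s)^2}$.

(i) Take $\Lambda_n=f_R(\hat L_1/a)$. For real $s,t,\kappa$, a second-order expansion on each tensor factor gives
\begin{multline*}
\langle V_n\psi^n_t,e^{i\kappa\hat L_1/a}V_n\psi^n_s\rangle\\
=e^{-(s^2+t^2)/2}\Big(1+\frac{st+i\kappa u-\kappa^2/(4a)}{n}+O(n^{-3/2})\Big)^n.
\end{multline*}
The limit is $e^{-2v^2}e^{i\kappa u-\kappa^2/(4a)}$. The left side has modulus at most $1$, and the Fourier transform of $f_R$ is integrable. Fourier inversion and dominated convergence therefore give \eqref{eq:k}.

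(ii) Let $O_n$ be any contractions on $E^{\otimes n}$, and put
\[
M_n(s,t)=\langle V_n\psi^n_{\bar t},\,O_nV_n\psi^n_s\rangle .
\]
These functions are entire and locally uniformly bounded. For Hermitian $L$ on $B$, the operator $e^{\hat L}$ commutes with $O_n$, so
\begin{equation}\label{eq:cs}
|M_n(s,t)|\le\|e^{\hat L}V_n\psi^n_s\|\,\|e^{-\hat L}V_n\psi^n_{\bar t}\|.
\end{equation}
Take $L=\alpha L_1+\beta L_2$. By \eqref{eq:mom1}, \eqref{eq:mom2} and the same expansion as above,
\begin{multline*}
\lim_{n\to\infty}\ln\|e^{\hat L}V_n\psi^n_s\|=(\Im s)^2+2\alpha\eta_1\Re s\\
+2\beta\eta_2\Im s+\alpha^2\eta_1+\beta^2\eta_2 .
\end{multline*}
Hence the logarithm of the right side of \eqref{eq:cs} tends to
\begin{multline*}
2(\Im u)^2+2(\Im v)^2+4\alpha\eta_1\Re v+4\beta\eta_2\Im u\\
+2\alpha^2\eta_1+2\beta^2\eta_2 .
\end{multline*}
For $\alpha=-\Re v$ and $\beta=-\Im u$, this equals $q(s,t)$. By Montel's theorem, every subsequence of $M_n$ therefore has a further subsequence converging locally uniformly to an element of the unit ball of $\mathcal B$.

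Finally, choose $O_n$ so that the trace norm in (ii) equals $\iint M_n\,d\mu_0\,d\bar\mu_1$. Passing to such a convergent subsequence proves the bound.
\end{IEEEproof}

By part (i), $k_R$ is a positive semidefinite kernel. It is also real and continuous. So there is a continuous map $s\mapsto\chi_s$ into a Hilbert space with $\langle\chi_t,\chi_s\rangle=k_R(s,t)$. For a measure $\mu$, write $\|\mu\|_R=\|\int\chi_s\,d\mu(s)\|$.

The fourth lemma constructs the two input symbols.

\begin{lemma}\label{lem:cont}
There is a constant $C$, depending only on $a$ and $b$, with the following property. For every $R>0$, there are finitely supported complex measures $\mu_0,\mu_1$ on $\mathbb R$ such that
\begin{gather*}
\|\mu_0\otimes\bar\mu_1\|_{\mathcal B^*}\le C,\\
\|\mu_0-\mu_1\|_R\le1,\qquad\|\mu_0+\mu_1\|_R^2\ge R .
\end{gather*}
\end{lemma}

\begin{IEEEproof}
1) \emph{The receiver.} For $|s|\ge R$, we have $\|\chi_s\|^2\le R\sqrt{a/\pi}\,e^{-a(|s|-R)^2}$. Thus
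\[
\chi(z)=\int_{\mathbb R}e^{zs^2/2}\chi_s\,ds
\]
is holomorphic on the half-plane $\Re z<a$. Put $z_*=(a+b)/2$ and $\chi_*=\chi(z_*)$. Since $z_*>0$ and $k_R\ge0$,
\begin{equation}\label{eq:mass}
\|\chi_*\|^2\ge\iint k_R(s,t)\,ds\,dt=\sqrt{2\pi}\,R .
\end{equation}

2) \emph{The environment.} For an angle $\theta$, define the functional
\begin{equation}\label{eq:Gamma}
\Gamma_\theta(z_0,z_1)[M]=2e^{i\theta}\iint_{\mathbb R^2}M(s,t)\,e^{(z_0s^2+z_1t^2)/2}\,d\xi\,dv,
\end{equation}
where $s=e^{i\theta}\xi+v$ and $t=e^{i\theta}\xi-v$. Put $z=(z_0+z_1)/2$. For $M$ in the unit ball of $\mathcal B$, the integrand has modulus at most
\begin{equation}\label{eq:dom}
\exp\big\{c_\theta(z)\xi^2+(\Re z-a)v^2+|z_0-z_1|\,|\xi v|\big\},
\end{equation}
where $c_\theta(z)=\Re(ze^{2i\theta})+b\sin^2\theta$.

Suppose that $c_\theta(w)<0$ and $\Re w<a$. By \eqref{eq:dom}, $\Gamma_\theta$ is a holomorphic $\mathcal B^*$-valued function on $D\times D$ for some open disc $D$ centered at $w$. Suppose further that $c_\theta(w)<0$ for all $\theta\in[\theta_1,\theta_2]$. Then Cauchy's theorem in the variable $u$, for each fixed $v$, shows that $\Gamma_{\theta_1}=\Gamma_{\theta_2}$ near $(w,w)$.

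We use three angles, for which
\begin{gather*}
c_{\pi/2}(z)=b-\Re z,\qquad c_{\pi/4}(z)=b/2-\Im z,\\
c_0(z)=\Re z .
\end{gather*}
Let $H=b+1$, $w_1=z_*+iH$ and $w_2=-1+iH$. The angle $\pi/2$ is admissible on the segment $[z_*,w_1]$, and the angle $\pi/4$ is admissible on the segment $[w_1,w_2]$. At the two corners,
\begin{align*}
c_\theta(w_1)&\le(z_*-b)\cos2\theta-(H-b/2)\sin2\theta<0,\\
c_\theta(w_2)&\le-\cos2\theta-(H-b/2)\sin2\theta<0,
\end{align*}
for $\theta\in[\pi/4,\pi/2]$ and $\theta\in[0,\pi/4]$, respectively. Therefore $\Gamma_{\pi/2}=\Gamma_{\pi/4}$ near $(w_1,w_1)$, and $\Gamma_{\pi/4}=\Gamma_0$ near $(w_2,w_2)$. Define
\[
\Gamma_*=\Gamma_{\pi/2}(z_*,z_*),\qquad C=\|\Gamma_*\|_{\mathcal B^*}+1 .
\]
This constant does not depend on $R$.

3) \emph{Moving from $z_*$ to $w_2$.} For finitely supported complex measures $\pi_0,\pi_1$ in the plane, write $\chi(\pi_j)=\int\chi\,d\pi_j$ and $\Gamma_\theta(\pi_0,\pi_1)=\iint\Gamma_\theta\,d\pi_0\,d\pi_1$. Call an open disc \emph{reached at angle $\theta$} if, for every $\varepsilon>0$, it supports measures $\pi_0,\pi_1$ with
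\begin{equation}\label{eq:reach}
\|\Gamma_\theta(\pi_0,\pi_1)-\Gamma_*\|<\varepsilon,\quad\|\chi(\pi_j)-\chi_*\|<\varepsilon\ \ (j=0,1).
\end{equation}
Small discs around $z_*$ are reached at angle $\pi/2$, by point masses at $z_*$.

Let $D$ be reached at angle $\theta$, with $\chi$ holomorphic on $D$ and $\Gamma_\theta$ holomorphic on $D\times D$. We claim that every open disc $D'\subset D$ is reached at the same angle.

Take $\pi_0,\pi_1$ in $D$ satisfying \eqref{eq:reach}. The map
\[
z\mapsto\big(\Gamma_\theta(\delta_z,\pi_1),\,\chi(z)\big)
\]
is holomorphic on $D$, with values in a Banach space. A continuous linear functional that annihilates its values on $D'$ annihilates all of its values, by the identity theorem. By the Hahn--Banach theorem, all of its values lie in the closed span of the values on $D'$. So we can replace $\pi_0$ by a measure $\pi_0'$ in $D'$ and retain the strict inequalities \eqref{eq:reach}. With $\pi_0'$ now fixed, we apply the same argument to $z\mapsto(\Gamma_\theta(\pi_0',\delta_z),\chi(z))$ and replace $\pi_1$. This proves the claim.

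By compactness, a single disc radius works at every point of the two segments. Applying the claim finitely many times, and changing the angle at the corners, we find that a small disc around $w_2$ is reached at angle $0$. We may take this disc inside the half-plane $\Re z<0$.

4) \emph{Returning to measures on the line.} Take $\pi_0,\pi_1$ in that disc satisfying \eqref{eq:reach}. Let $\nu_j$ be the measure on $\mathbb R$ with the integrable density $\int e^{zs^2/2}d\pi_j(z)$. Since $ds\,dt=2\,d\xi\,dv$ when $\theta=0$,
\[
\Gamma_0(\pi_0,\pi_1)=\nu_0\otimes\nu_1,\qquad\chi(\pi_j)=\int\chi_s\,d\nu_j(s).
\]
The map $s\mapsto\chi_s$ is bounded and continuous. So is the map $(s,t)\mapsto\delta_{(s,t)}\in\mathcal B^*$ on $\mathbb R^2$, by Cauchy's estimates. We may therefore replace each $\nu_j$ by a finitely supported measure and retain the three inequalities.

Set $\mu_0=\nu_0$ and $\mu_1=\bar\nu_1$. The kernel $k_R$ and the density $e^{z_*s^2/2}$ are real, so conjugating $\nu_1$ does not change its distance from $\chi_*$. We obtain
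\begin{gather*}
\|\mu_0\otimes\bar\mu_1\|_{\mathcal B^*}<\|\Gamma_*\|+\varepsilon,\qquad\|\mu_0-\mu_1\|_R<2\varepsilon,\\
\|\mu_0+\mu_1\|_R>2\|\chi_*\|-2\varepsilon .
\end{gather*}
By \eqref{eq:mass}, a sufficiently small $\varepsilon$ gives the lemma.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:red} gives \eqref{eq:adv}, and the rest of the argument uses nothing else. Take $R=8C+19$ and the measures of Lemma~\ref{lem:cont}. Form $\Phi^n_0,\Phi^n_1$ and $\Lambda_n$ as in Lemma~\ref{lem:lim}. By part (i) of that lemma, $t_\pm\to\|\mu_0\pm\mu_1\|_R^2$. Together with part (ii), this shows that for all large $n$,
\begin{gather*}
t_+\ge8C+18,\qquad t_-\le2,\\
\big\|(\N^c)^{\otimes n}(\ket{\Phi^n_0}\bra{\Phi^n_1})\big\|_1\le C+1 .
\end{gather*}
Then $t_-/(t_++t_-)\le1/10$, and $h(1/10)<1/2$. The left side of \eqref{eq:Zcond} thus exceeds $4C+9$, while the right side is at most $4C+4$. Lemma~\ref{lem:Z} applied to $\N^{\otimes n}$, followed by \eqref{eq:lsd}, gives $Q(\N)>0$.
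\end{IEEEproof}

The theorem yields a characterization of positive capacity.

\begin{corollary}\label{cor:iff}
For every channel $\N$, the following are equivalent:
\begin{enumerate}
\item $Q(\N)>0$.
\item Some tensor power of $\N$ violates CHSH.
\item Some tensor power of $\N$ fails \eqref{eq:S}.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
If $Q(\N)>0$, a long enough code transmits half of a Bell pair with fidelity arbitrarily close to one. Apply the adjoint of the decoder to the two observables that give the CHSH value $2\sqrt2$. The results are Hermitian contractions on $B^{\otimes n}$ that satisfy \eqref{eq:chsh}. So 1) implies 2). Lemma~\ref{lem:red} shows that 2) implies 3). Theorem~\ref{thm:main} and $Q(\N^{\otimes n})=nQ(\N)$ show that 3) implies 1).
\end{IEEEproof}

\begin{corollary}\label{cor:state}
If a state $\rho_{RB}$ violates CHSH, then entanglement can be distilled from it at a positive rate with one-way classical communication, in either direction.
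\end{corollary}

\begin{IEEEproof}
Restrict $R$ to the support of $\rho_R$. Then $\rho_{RB}=(\mathrm{id}\otimes\N)(\ket\sigma\bra\sigma)$ for a channel $\N$ and a vector $\sigma_{RA}$ of full Schmidt rank. This channel violates CHSH, so $I_c(\tau,\N^{\otimes n})>0$ for some $n$ and $\tau$.

A filter on $R^{\otimes n}$ turns $\sigma^{\otimes n}$ into a purification of $\tau$ with positive probability. The holder of $R$ applies it to successive blocks and announces the successes. The retained blocks have $S(B^n)-S(R^nB^n)>0$. By the hashing inequality \cite{dw}, this difference is an achievable one-way distillation rate per retained block. The other direction follows because \eqref{eq:chsh} is symmetric in the two parties.
\end{IEEEproof}

\begin{remark}
The order of the choices matters. The window $R$ is fixed first, then the measures, and the block length $n$ last. The coefficients produced by Lemma~\ref{lem:cont} may be very large, and the resulting rate is divided by the normalization $Z$ and by $n$. The proof gives no explicit block length or rate, and we make no claim that the codes are practical.
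\end{remark}

\section{On the Threshold of the Depolarizing Channel}\label{sec:dep}

The qubit depolarizing channel with error probability $p$ is
\begin{equation}
\mathcal D_p(X)=\lambda X+(1-\lambda)\frac{\tr X}{2}\,1,\qquad\lambda=1-\frac{4p}{3}.
\end{equation}
It applies each Pauli error with probability $p/3$. For $K=\ket1\bra0$, the two sides of \eqref{eq:S} are $2\lambda^2\ket0\bra0$ and the identity. Theorem~\ref{thm:main} therefore gives $Q(\mathcal D_p)>0$ as soon as $\lambda>1/\sqrt2$, that is, for
\[
p<\tfrac34\big(1-1/\sqrt2\big)\approx0.21967 .
\]
A single use gives nothing more. Indeed, for traceless $K$ the right side of \eqref{eq:S} is $\tr(K^\dagger K)$ times the identity, so \eqref{eq:S} holds when $\lambda^2\le1/2$. An entangled input on three uses passes this barrier.

\begin{theorem}\label{thm:dep}
$Q(\mathcal D_p)>0$ for all $0\le p\le0.2212$.
\end{theorem}

The proof evaluates \eqref{eq:adv} with the following formula.

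\begin{lemma}\label{lem:formula}
Let $\psi,\varphi$ be orthonormal inputs of a channel $\N$. Let $\omega_j$ and $\ket j$ be the eigenvalues and eigenvectors of $\omega=\N(\ket\psi\bra\psi)$, and let $X=\N(\ket\varphi\bra\psi)$. If $\omega$ has full rank, then
\begin{equation}\label{eq:formula}
\eta(\varphi)+\eta(i\varphi)=2\sum_{j,k}\frac{|X_{jk}|^2}{\omega_j+\omega_k}.
\end{equation}
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:formula}]
Put $\Delta=X+X^\dagger$. The expression maximized in \eqref{eq:eta} is
\[
\tr L\Delta-\frac12\sum_{j,k}(\omega_j+\omega_k)|L_{jk}|^2 .
\]
Its maximum is $\frac12\sum_{j,k}|\Delta_{jk}|^2/(\omega_j+\omega_k)$. For $i\varphi$, the matrix $\Delta$ becomes $i(X-X^\dagger)$. Adding the two values and using the parallelogram law gives \eqref{eq:formula}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:dep}]
Apply Lemma~\ref{lem:formula} to $\mathcal D_p^{\otimes3}$ with
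\begin{align*}
\psi=W&=(\ket{100}+\ket{010}+\ket{001})/\sqrt3,\\
\varphi=W'&=(\ket{011}+\ket{101}+\ket{110})/\sqrt3 .
\end{align*}
Put $\tau=\lambda^2$, $x=(1+\lambda)/2$ and $y=(1-\lambda)/2$. One use of the channel maps $\ket0\bra0$ to $\mathrm{diag}(x,y)$ and $\ket1\bra1$ to $\mathrm{diag}(y,x)$, and it multiplies the off-diagonal entries by $\lambda$.

The state $\omega$ is block diagonal in the Hamming weight. The weight-one block has diagonal entries $(x^3+2xy^2)/3$ and off-diagonal entries $\tau x/3$. The weight-two block is obtained by exchanging $x$ and $y$. Write $W_\perp$ and $W'_\perp$ for the two-dimensional complements of $W$ and $W'$ within their blocks. The eigenvalues of $\omega$ are
\begin{align*}
\omega_{000}&=x^2y, & \omega_{111}&=xy^2,\\
\omega_W&=\tfrac{x^3+2xy^2+2\tau x}{3}, & \omega_{W'}&=\tfrac{y^3+2x^2y+2\tau y}{3},\\
\omega_{W_\perp}&=\tfrac{x^3+2xy^2-\tau x}{3}, & \omega_{W'_\perp}&=\tfrac{y^3+2x^2y-\tau y}{3}.
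\end{align*}

The operator $X$ raises the weight by one. At the two ends,
\[
\bra WX\ket{000}=\bra{111}X\ket{W'}=\frac{2\lambda xy}{\sqrt3}=\frac{\lambda(1-\tau)}{2\sqrt3},
\]
and by permutation symmetry these are the only nonzero entries involving $000$ or $111$. Identify each string of weight one with its complement. The part of $X$ from weight one to weight two is then the $3\times3$ matrix with diagonal entries $\lambda\tau/3$ and off-diagonal entries $\lambda(x^2+y^2)/3=\lambda(1+\tau)/6$. It acts as $\lambda(1+2\tau)/3$ from $W$ to $W'$, and as $-\lambda(1-\tau)/6$ from $W_\perp$ to $W'_\perp$.

The corresponding denominators in \eqref{eq:formula} are
\begin{align*}
\omega_{000}+\omega_W&=x(1+y+2\tau)/3,\\
\omega_{W'}+\omega_{111}&=y(1+x+2\tau)/3,\\
\omega_W+\omega_{W'}&=(1+3\tau)/4,\\
\omega_{W_\perp}+\omega_{W'_\perp}&=(1-\tau)/4 .
\end{align*}
Substituting, and combining the two end terms, we obtain
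\begin{multline}\label{eq:W}
\eta(\varphi)+\eta(i\varphi)=\frac{12\tau(1-\tau^2)}{9+23\tau+16\tau^2}\\
+\frac{8\tau(1+2\tau)^2}{9(1+3\tau)}+\frac{4\tau(1-\tau)}{9}.
\end{multline}
At $\tau=1/2$, this equals $2218/2205$. At $\tau=0.497$, the three terms exceed $0.1841$, $0.7051$ and $0.1111$, so their sum is still greater than one.

Thus \eqref{eq:adv} holds for $\mathcal D_p^{\otimes3}$ when $\lambda^2=0.497$, and the proof of Theorem~\ref{thm:main} gives a positive capacity there. If $p\le0.2212$, then $\lambda^2>0.497$. The receiver can add depolarizing noise to reduce this case to the previous one.
\end{IEEEproof}

\begin{remark}
Theorem~\ref{thm:main} gives similar bounds for other channels. For the $d$-dimensional depolarizing channel $\rho\mapsto\lambda\rho+(1-\lambda)1/d$, the choice $K=\ket1\bra0$ shows that $Q>0$ whenever $2\lambda^2>\lambda+2(1-\lambda)/d$. For a qutrit, this holds when $\lambda>2/3$.

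For a qubit channel, let $s_1,s_2$ be the two largest singular values of the linear part of its action on Bloch vectors. The Choi state violates CHSH when $s_1^2+s_2^2>1$ \cite{horo}. For example, the channel that applies $\sigma_x$ and $\sigma_z$ with probability $p$ each, and never applies $\sigma_y$, has positive capacity for $p<(1-1/\sqrt2)/2\approx0.1464$.
\end{remark}

\section{Conclusion and Discussions}\label{sec:conc}

We have shown that a channel has positive quantum capacity exactly when one of its tensor powers violates the CHSH inequality. The proof turns an arbitrarily small violation into a gap between two Gaussian tail exponents, and exploits that gap with a binary input that gives the receiver a Z-channel. CHSH cannot be replaced by an arbitrary Bell inequality, since PPT states can violate other Bell inequalities \cite{vb} and PPT channels have zero quantum capacity.

We have not determined the exact threshold of the depolarizing channel. It now lies between $0.2212$ and $1/4$. The three-qubit input in Theorem~\ref{thm:dep} was not optimized, and any block that satisfies \eqref{eq:adv} at a higher noise level would improve the bound. By Corollary~\ref{cor:iff}, the threshold is strictly below $1/4$ if and only if \eqref{eq:S} holds for all tensor powers at some $p<1/4$. This restates the problem as a quadratic operator inequality that involves no entropies. The example \eqref{eq:W} shows that the tensor powers cannot be dropped from it.

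It would also be useful to make Lemma~\ref{lem:cont} quantitative. This would give an explicit lower bound on the capacity in terms of the size of the CHSH violation.

\appendices
\section{}
Let $U=\pm$ be a classical bit, and let $\rho_\pm\ge0$ be the corresponding subnormalized states of $E$, with $\tr(\rho_++\rho_-)=1$. We show that
\begin{equation}\label{eq:ent}
H(U|E)\ge1-\|\rho_+-\rho_-\|_1 .
\end{equation}
Bounds of this type are known \cite{audenaert}; we include a proof for arbitrary priors.

Put $\omega=(\rho_++\rho_-)/2$ and $\Delta=(\rho_+-\rho_-)/2$, and work on the support of $\omega$. With $S(X)=-\tr X\log X$, define
\[
g(r)=2S(\omega)-S(\omega+r\Delta)-S(\omega-r\Delta).
\]
Then $g(0)=0$ and $g(1)=1-H(U|E)$. For $0\le r<1$,
\[
g'(r)=\tr\Delta\big[\log(\omega+r\Delta)-\log(\omega-r\Delta)\big].
\]
Since $-\omega\le\Delta\le\omega$, both $\omega\pm r\Delta$ lie between $(1-r)\omega$ and $(1+r)\omega$. By operator monotonicity of the logarithm, the bracket has norm at most $\log\frac{1+r}{1-r}$. Therefore
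\[
g(1)\le\|\Delta\|_1\int_0^1\log\frac{1+r}{1-r}\,dr=2\|\Delta\|_1,
\]
which is \eqref{eq:ent}.

\end{document}
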